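\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hv}{\vec{\mathcal{H}}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\am}{\mathfrak{a}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\two}{\operatorname{II}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{bem}[thm]{Remark}

\begin{document}
\begin{center}\LARGE Existence of extremal surfaces in spacetimes satisfying the null energy condition\end{center}
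\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct closed spacelike surfaces with vanishing mean curvature vector in four-dimensional spacetimes satisfying the null energy condition. We prove that every compact domain of dependence whose inner and outer edges are barriers contains a smooth, embedded, stable surface of this kind. Further, we show that it has least area among the extremal surfaces enclosing the inner edge, and that its area equals Wall's maximin value. No symmetry or smallness is assumed.
\end{abstract}

\section{Introduction}

A spacelike surface $\Sigma$ in a four-dimensional spacetime $(\M,g)$ is called \emph{extremal} if its mean curvature vector $\Hv$ vanishes. In terms of the two null expansions, this is the system
\[
\theta_+=\theta_-=0.
\]
Extremal surfaces are the critical points of area. However, rapid oscillations increase the area if they are spacelike and decrease it if they are timelike, so these surfaces cannot be found by minimizing or maximizing.

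Hubeny--Rangamani--Takayanagi \cite{HRT} proposed that the extremal surface of least area in a homology class measures entropy in holography, and its existence has been a basic question in that subject since. Wall \cite{Wall} suggested obtaining it by a \emph{maximin} procedure: minimize area in each Cauchy slice, then maximize over the slices. Marolf--Wall--Wang \cite{MWW} restricted the procedure to slices with a fixed boundary. In this form it is used to argue that an extremal surface lies between any two suitable barriers, see for example \cite{BGPS,EPS}. See also \cite{HH} for dual formulations. These arguments yield a maximizing slice that is only achronal, and they take the regularity of the resulting surface for granted. To our knowledge, it has remained open whether a smooth, spacelike extremal surface exists, apart from symmetric and perturbative situations.

Much more is known when the surface is confined to a given hypersurface and only one equation is imposed. In an initial data set, Andersson--Metzger \cite{AM} and Eichmair \cite{Eichmair} solved $\theta_+=0$ between barriers, building on the work of Schoen--Yau \cite{SY} on Jang's equation. In a null hypersurface, Roesch--Scheuer \cite{RS} solved it by a flow. Foliations of null hypersurfaces by surfaces with $g(\Hv,\Hv)$ constant were constructed by Kr\"oncke--Wolff \cite{KW,KW2} and Lambert--Scheuer \cite{LS}. For the full system there is no such hypersurface, and a new difficulty appears: approximate solutions may become null.

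Our main result settles the existence problem for closed surfaces in a compact wedge.

\begin{thm*}
Let $(\M,g)$ be a globally hyperbolic four-dimensional spacetime satisfying the null energy condition. Let $\Omega$ be a compact region in a spacelike Cauchy hypersurface, with an inner and an outer boundary whose mean curvature vectors are spacelike and point into $\Omega$. If the domain of dependence of $\Omega$ is compact, then its interior contains a smooth, closed, embedded, stable extremal surface enclosing the inner boundary. This surface has least area among all enclosing extremal surfaces, and its area equals the maximin value.
\end{thm*}

The precise statement is Theorem \ref{thm_main}. Vacuum spacetimes with any cosmological constant are included.

Our choice of null frame resembles an idea of Kr\"oncke--Wolff \cite{KW}, which goes back to Wolff \cite{Wolff}. On a null cone, they remove the boost freedom of the null frame by means of the positive expansion $\underline\theta$ of the cone. This gives a scalar second fundamental form $\underline\theta\chi$ and a torsion $\zeta-d\log\underline\theta$. These satisfy a null Simons identity, and estimates from Riemannian hypersurface theory then show that an a-priori class of surfaces is preserved. On an extremal surface both expansions vanish. We fix the frame by the two null components of a spacelike Jacobi field.

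To have such a field, we add a dimension, as is done for Jang's equation. We look for an extremal submanifold of $\M\times\R$ that is a graph over an unknown slice of the wedge, with height $0$ on the inner boundary and height $R$ on the outer boundary. The vertical translation is then a spacelike Jacobi field. In the null frame it selects, the tilt of the slice satisfies a differential inequality in which the null energy condition has a favorable sign. We combine it with a null Simons identity and with the methods of Bartnik \cite{Bartnik}, Korevaar \cite{Korevaar} and Schoen--Simon--Yau \cite{SSY}. This shows that the graphs stay in a compact a-priori class, and that their tilt and curvature are bounded independently of $R$ away from the boundary. As $R\to\infty$, suitable level sets converge to an extremal surface. We use a degree argument, whereas \cite{KW} uses a flow.

The paper is structured as follows. In Section \ref{sec_prelim}, we fix the setting and recall the null geometry that we need. In Section \ref{sec_apriori}, we introduce the a-priori class and prove the estimates. We construct the graphs in Section \ref{sec_graphs} and prove the main result in Section \ref{sec_surfaces}. Section \ref{sec_outlook} contains some comments. Two technical lemmas are proved in the Appendix.

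\section{Preliminaries}\label{sec_prelim}

\subsection{Wedges and slices}

Throughout, $(\M,g)$ is smooth, globally hyperbolic and four-dimensional, and $\Ric(\ell,\ell)\ge0$ for all null vectors $\ell$. Let $S$ be a smooth spacelike Cauchy hypersurface. By \cite{BS}, there is an orthogonal splitting $\M=\R\times S$ with temporal function $t$ and $S=\{t=0\}$. We write $T$ for the future unit normal of the level sets of $t$, and $|\cdot|_E$ for the norm of the Riemannian metric $g+2T^\flat\otimes T^\flat$. Our convention is $\Hv=\tr\two$, so that $\Hv$ points inward on a round sphere in Minkowski space.

\begin{defi}\label{defi_wedge}
Let $\Omega\subset S$ be a compact, connected, smooth domain whose boundary is the disjoint union of two non-empty closed surfaces $\partial_0\Omega$ and $\partial_1\Omega$. Let $E$ be the inward unit normal of $\partial\Omega$ in $\Omega$. We call the domain of dependence $W$ of $\Omega$ a \emph{barrier wedge} if $W$ is compact and the mean curvature vector of $\partial\Omega$ satisfies
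\begin{equation}\label{eq_barrier}
\Hv=HE+H'T,\qquad H>|H'|.
\end{equation}
\end{defi}

We fix a barrier wedge. A \emph{slice} is a spacelike graph $M=\{t=\tau\}$ over $\Omega$ with $\tau=0$ on $\partial\Omega$. Slices are acausal, lie in $W$, and have uniformly bounded volume. Let $\am(M)$ be the infimum of the areas of closed surfaces in $M$ that bound a domain together with $\partial_0\Omega$. The \emph{maximin value} is
\[
\am:=\sup_M\am(M)\le|\partial_0\Omega|.
\]
A closed, embedded, achronal, spacelike surface in the interior of $W$ is \emph{enclosing} if its projection to $\Omega$ bounds a domain together with $\partial_0\Omega$. It may be disconnected. The following focusing argument is due to Wall \cite{Wall}.

\begin{lem}\label{lem_focusing}
Every enclosing extremal surface $\Sigma$ satisfies $|\Sigma|\ge\am$.
\end{lem}
\begin{proof}
The set $\partial I^+(\Sigma\cup(S\setminus\Omega))$ is an achronal Lipschitz graph containing $\Sigma$. Let $B$ be its compact part between $\partial_0\Omega$ and $\Sigma$. For a slice $M$, the set $U=M\cap(J^+(B)\cup J^-(B))$ contains a neighborhood of $\partial_0\Omega$ in $M$ and misses $\partial_1\Omega$. Each point of its boundary in the interior of $M$ lies on an outward null normal geodesic of $\Sigma$, future or past directed, with no focal point before it. Each point of $\Sigma$ gives at most one such point, because $M$ is acausal. Along these geodesics the area element does not increase, by the Raychaudhuri equation. So $U$ has relative perimeter at most $|\Sigma|$, and smoothing gives $\am(M)\le|\Sigma|$.
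\end{proof}

We say that the null energy condition is \emph{strict} if $\Ric(\ell,\ell)>0$ on $W$. A causal vector $v$ is a sum of two null vectors in a plane containing $T$. Expanding $\Ric(v,v)$ accordingly gives
\begin{equation}\label{eq_nec}
\Ric(v,v)\ge c\ip{T,v}^2-C|\ip{v,v}|\qquad\text{on }W,
\end{equation}
with $c=0$ in general and $c>0$ in the strict case. Unless stated otherwise, constants depend only on $g$, $t$ and $\Omega$.

\subsection{Null geometry of extremal submanifolds}

Let $\Gamma$ be a spacelike submanifold of codimension $2$ in $\M$ or in $(\M\times\R,g+dz^2)$. Let $(e_i)$ be an orthonormal tangent frame, and let $(n,e)$ be an orthonormal normal frame with $n$ future timelike. We denote by $k$ and $h$ the tangential parts of $\nabla n$ and $\nabla e$, and define $\zeta$ by $\nabla^\perp n=\zeta e$. Set
\[
\ell_\pm=n\pm e,\qquad\chi_\pm=k\pm h,\qquad\theta_\pm=\tr\chi_\pm,\qquad\rho_\pm=\Ric(\ell_\pm,\ell_\pm).
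\]
Then $\two=\frac12(\chi_-\ell_++\chi_+\ell_-)$. On quantities that scale like $\ell_\pm$ under boosts, we use the derivative $D=\nabla\mp\zeta$, and $D^2$ denotes its Laplacian. With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, the Codazzi equation is
\begin{equation}\label{eq_codazzi}
D_i(\chi_\pm)_{jk}-D_j(\chi_\pm)_{ik}=\ip{R(e_i,e_j)\ell_\pm,e_k}.
\end{equation}

Assume that $\Gamma$ is extremal. Under the variation $\frac12(v_-\ell_+-v_+\ell_-)$, the expansions change by $\delta\theta_\pm=\pm(\J v)_\pm$, where the Jacobi operator is
\begin{equation}\label{eq_jacobi}
(\J v)_\pm=-D^2v_\pm+\left(\tfrac12\ip{\chi_+,\chi_-}+\omega\right)v_\pm-\tfrac12\left(|\chi_\pm|^2+\rho_\pm\right)v_\mp
\end{equation}
and $\omega=\frac12\Ric(\ell_+,\ell_-)-\ip{R(n,e)e,n}$. In $\M$, the null energy condition makes this system cooperative, cf.\ \cite{EF}. We call a closed extremal surface \emph{stable} if each component carries a non-zero pair $v_\pm\ge0$ with $(\J v)_\pm\ge0$.

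We measure tilt by
\[
a_\pm=-\ip{T,\ell_\pm},\qquad\Lambda=-\ip{T,n},\qquad\sigma=-\ip{T,e},\qquad\nu=\sqrt{a_+a_-}.
\]
Then $\nu^2=\Lambda^2-\sigma^2=1+|T^\top|^2$. Thus $\nu$ is independent of the frame, $1\le\nu\le\Lambda$, and $\nu^2\le1+C|\nabla t|^2$. A Lorentz transformation of tilt $\Lambda$ stretches both vectors and bivectors by at most $C\Lambda$. We apply this to $(n,e,e_i)$ and to the frame in which $n$ is parallel to $T^\perp$. It follows that the components of $\nabla^mR$ in the frame $(n,e,e_i)$ are $O(\Lambda^{2+m})$, and that
\begin{equation}\label{eq_sizes}
|e_i|_E+|e_i\wedge e_j|_E+|n\wedge e|_E\le C\nu,\qquad|\ell_\pm\wedge e_i|_E\le Ca_\pm,\qquad|\omega|+|\Delta t|\le C\nu^2.
\end{equation}

\subsection{Graphs and the choice of null frame}

Let $M$ be a slice, $u\colon M\to\R$ a smooth function, and $\Gamma\subset\M\times\R$ its graph. We take $n$ to be the normal of $M$ and $e$ the upward normal of $\Gamma$ in $M\times\R$. With $Z=\partial_z$, set
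\[
f=\ip{Z,e}\in(0,1],\qquad Y=\nabla\log f,\qquad A=\max(|\chi_+|,|\chi_-|).
\]
This is the null frame in which $\ip{Z,\ell_\pm}=\pm f$. The tensors $f\chi_\pm$ and $\pm\zeta-Y$ play the roles of the scalar second fundamental form and the torsion in \cite{KW}. Differentiating $\ip{Z,e}=f$ and $\ip{Z,n}=0$ gives
\begin{equation}\label{eq_first}
fY=h(Z^\top),\qquad f\zeta=-k(Z^\top).
\end{equation}
If $\Gamma$ is extremal, then $\Delta z=0$ and $\J(f,f)=0$. The sum and the difference of the two components of the latter equation are
\begin{align}
\Delta\log f&=-|Y|^2-|\zeta|^2-|h|^2-\tfrac14(\rho_++\rho_-)+\omega,\label{eq_f}\\
\dive\zeta&=\ip{k,h}-2\ip{Y,\zeta}+\tfrac14(\rho_+-\rho_-).\label{eq_zeta}
\end{align}

\section{The a-priori class}\label{sec_apriori}

In this section and the next, we assume that the null energy condition is strict.

\begin{defi}
For $R\ge0$, let $\G_R$ be the class of extremal graphs $\Gamma$ over slices with $u=0$ on $\partial_0\Omega$ and $u=R$ on $\partial_1\Omega$.
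\end{defi}

On such a graph, $0\le z\le R$ by the maximum principle. The projections of $\ell_\pm$ to $\M$ have squared length $-f^2$, so \eqref{eq_nec} gives
\begin{equation}\label{eq_rho}
\rho_\pm\ge ca_\pm^2-C.
\end{equation}

\subsection{Two differential inequalities}

\begin{lem}\label{lem_tilt}
On $\Gamma\in\G_R$, we have $|\nabla\log\Lambda|\le|k|+|\zeta|+C\nu$ and
\[
\Delta\log(\Lambda f^{-3/2})\ge\tfrac34|Y|^2+c\left(|k|^2+|h|^2+|\zeta|^2+\Lambda^2\right)-C\nu^2.
\]
\end{lem}
\begin{proof}
We have $\nabla\Lambda=-k(T^\top)+\sigma\zeta+O(\nu\Lambda)$. Since $k$ is trace-free in dimension three and $|T^\top|^2+\sigma^2\le\Lambda^2$, this gives
\begin{equation}\label{eq_gradtilt}
|\nabla\log\Lambda|\le\left(\tfrac23|k|^2+|\zeta|^2\right)^{1/2}+C\nu.
\end{equation}
Tracing \eqref{eq_codazzi} gives $(\dive k)_j=h(\zeta)_j+\sum_i\ip{R(e_i,e_j)n,e_i}$. Hence
\[
\Delta n=2h(\zeta)+\sum_{i,j}\ip{R(e_i,e_j)n,e_i}e_j+(\dive\zeta-\ip{k,h})e+(|k|^2+|\zeta|^2)n.
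\]
We pair this with $T$ and insert \eqref{eq_zeta}. By \eqref{eq_sizes}, the curvature term contributes $O(\nu^2\Lambda)$, and the derivatives of $T$ contribute $O(\Lambda\nu(|k|+|\zeta|+\nu))$. Therefore
\[
\frac{\Delta\Lambda}{\Lambda}=|k|^2+|\zeta|^2-\frac2\Lambda\ip{\zeta,\sigma Y+h(T^\top)}+\frac{\sigma}{4\Lambda}(\rho_+-\rho_-)+O\big(\nu(|k|+|\zeta|+\nu)\big).
\]
The third term on the right is bounded in absolute value by
\[
2|\zeta|\left(|Y|^2+|h|^2\right)^{1/2}\le\tfrac43|\zeta|^2+\tfrac34\left(|Y|^2+|h|^2\right).
\]
Using \eqref{eq_gradtilt} and \eqref{eq_f}, we obtain
\begin{align*}
\Delta\log(\Lambda f^{-3/2})\ge{}&\tfrac13|k|^2+\tfrac16|\zeta|^2+\tfrac34\left(|Y|^2+|h|^2\right)\\
&+\sum_\pm\left(\frac38\pm\frac{\sigma}{4\Lambda}\right)\rho_\pm-C\nu(|k|+|\zeta|+\nu).
\end{align*}
The coefficients of $\rho_\pm$ lie in $[\frac18,\frac58]$. So the sum is at least $c\Lambda^2-C$ by \eqref{eq_rho}, and Young's inequality finishes the proof.
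\end{proof}

\begin{lem}\label{lem_curv}
There is $q\in(1,\frac43)$ with the following property. Let $\chi\in\{\chi_+,\chi_-\}$ and $G=\nabla\log|\chi|$. At points where $|\chi|=A\ge\Lambda$,
\[
\Delta\log(|\chi|f^{-3/2})+q|G|^2-\tfrac32q\ip{G,Y}\ge c\left(A^2+|G|^2+|Y|^2\right)-C\Lambda^2.
\]
\end{lem}
\begin{proof}
Let $\chi=\chi_\pm$ and $\xi=\pm\zeta$, so that $D|\chi|=|\chi|(G-\xi)$. For any $\kappa<\frac23$, Lemma \ref{lem_simons} gives
\[
\dive(G-\xi)+|G-\xi|^2\ge|k|^2-|h|^2+\kappa|G-\xi|^2-C_\kappa\Lambda^2.
\]
We have $\pm\ip{k,h}=\frac14(|\chi_\pm|^2-|\chi_\mp|^2)\ge0$, so $\dive\xi\ge-2\ip{Y,\xi}-C\Lambda^2$ by \eqref{eq_zeta}. Together with \eqref{eq_f}, this shows that the left side of the claim is at least $|k|^2+\frac12|h|^2-C_\kappa\Lambda^2$ plus
\[
q|G|^2-\tfrac32q\ip{G,Y}-(1-\kappa)|G-\xi|^2-2\ip{Y,\xi}+\tfrac32\left(|Y|^2+|\xi|^2\right).
\]
For $q=1$ and $\kappa=\frac23$, this quadratic form in $(G,\xi,Y)$ has the matrix
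\[
\begin{pmatrix}2/3&1/3&-3/4\\1/3&7/6&-1\\-3/4&-1&3/2\end{pmatrix}.
\]
Its leading minors are $\frac23$, $\frac23$ and $\frac{17}{96}$. Thus the form remains positive definite for $q$ slightly larger than $1$ and $\kappa$ slightly smaller than $\frac23$.
\end{proof}

We fix this $q$ from now on.

\subsection{A-priori estimates for bounded height}

\begin{prop}\label{prop_gradient}
Every $\Gamma\in\G_R$ satisfies $\Lambda f^{-3/2}\le Ce^{CR}$.
\end{prop}
\begin{proof}
For constants $b,b'>0$, let $\Phi_\pm=\log(\Lambda f^{-3/2})\pm bt+b'z$. Let $p$ be a maximum point of $\max(\Phi_+,\Phi_-)$. It suffices to choose $b,b'$ independently of $R$ and $\Gamma$ so that $\Lambda\le C$ and $f\ge c$ at $p$.

Suppose that $p$ is an interior point. One of $\Phi_\pm$ has a maximum there, so $\nabla\log\Lambda-\frac32Y=\mp b\nabla t-b'\nabla z$. Lemma \ref{lem_tilt} and \eqref{eq_sizes} give
\[
c\,|b\nabla t\pm b'\nabla z|^2+c\Lambda^2\le C(1+b)\nu^2.
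\]
Note that $|\nabla z|^2=1-f^2$ and $|\ip{\nabla t,\nabla z}|=f|dt(e)|\le Cf\Lambda$. Also recall $\nu^2\le1+C|\nabla t|^2$. For $b$ large, Young's inequality therefore yields
\[
b'^2(1-f^2)+\Lambda^2\le C_b(1+b'^2f^2).
\]
If $b'$ is large in terms of $b$, this implies $f\ge c$ and $\Lambda\le C$.

Now suppose that $p\in\partial\Gamma$. Since $t(p)=0$, both $\Phi_+$ and $\Phi_-$ have a maximum at $p$. Write $n=\cosh\alpha\,T+\sinh\alpha\,E$ and let $\bar\mu=\sinh\alpha\,T+\cosh\alpha\,E$. The inward conormal of $\Gamma$ is $\mu=f\bar\mu+sZ$ with $s^2=1-f^2$, and $e=fZ-s\bar\mu$. Both $T^\top$ and $Z^\top$ are multiples of $\mu$. Since $k$ and $h$ are trace-free,
\[
k(\mu,\mu)=\ip{\Hv,n},\qquad h(\mu,\mu)=-s\ip{\Hv,\bar\mu},
\]
where $\Hv$ is the vector in \eqref{eq_barrier}. Let $\vartheta=\tanh\alpha$. By \eqref{eq_first} and the formula for $\nabla\Lambda$,
\[
\mu(\log f)=-\frac{1-f^2}{f}\ip{\Hv,\bar\mu},\qquad\mu(\log\Lambda)=\frac{\vartheta}{f}\ip{\Hv,n}+O(f\Lambda).
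\]
Since $\vartheta^2+\frac32\ge\frac52|\vartheta|$, we find
\[
\vartheta\ip{\Hv,n}+\tfrac32\ip{\Hv,\bar\mu}=\Lambda\left(H(\vartheta^2+\tfrac32)-\tfrac52H'\vartheta\right)\ge\tfrac32(H-|H'|)\Lambda.
\]
Moreover, $|\mu(t)|\ge cf(\Lambda-1)$. So $\mu(\Phi_\pm)\le0$ implies
\[
0\ge\frac{c\Lambda}{f}-Cf\Lambda+cbf(\Lambda-1)-b'.
\]
For $b$ large, this bounds $\Lambda/f$ in terms of $b$ and $b'$.
\end{proof}

\subsection{A-priori estimates independent of the height}

\begin{lem}\label{lem_flux}
Let $\Gamma\in\G_R$ be a graph over $M$. Then $\int_\Gamma f\le C$, and $\int_{\{z=z_0\}}|\nabla z|\le\am(M)$ for every regular value $z_0\in(0,R)$. In particular, the part of $\Gamma$ in any slab $\{|z-z_0|\le2\}$ has volume at most $C$.
\end{lem}
\begin{proof}
The first integral is the volume of $M$. The second is the flux of the vector field $f\nabla^Mu$ through $\{u=z_0\}$. This field has length less than one, and it is divergence free because $\tr h=0$. This gives the second bound. The last claim follows from $1\le f+|\nabla z|^2$ and the coarea formula.
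\end{proof}

\begin{prop}\label{prop_Lp}
Let $\Gamma\in\G_R$ and $2\le z_0\le R-2$. Then
\[
\int_{\{|z-z_0|\le1\}}(\Lambda+A)^{q+2}\le C.
\]
\end{prop}
\begin{proof}
For $b$ large and $\delta$ small, set
\[
\phi=\max(\Lambda,\delta A),\qquad w=e^{bt}\phi^q,\qquad X=\nabla\log w,\qquad V=\tfrac1qX-\tfrac32Y.
\]
We claim that, in the sense of distributions,
\begin{equation}\label{eq_div}
\dive(wV)\ge cw\left(\phi^2+|X|^2+|Y|^2\right)-Cw.
\end{equation}
Note that $\dive(wV)=\frac1q\Delta w-\frac32\dive(wY)$, and that $w$ is locally a maximum of smooth functions. So it suffices to check \eqref{eq_div} for each of these functions where it is maximal. There we have
\[
\frac{\dive(wV)}{w}=\Delta\log(\phi f^{-3/2})+\tfrac bq\Delta t+\tfrac1q|X|^2-\tfrac32\ip{X,Y}.
\]

Suppose that $\phi=\Lambda$. The form $\frac1q|X|^2-\frac32\ip{X,Y}+\frac34|Y|^2$ is positive definite because $q<\frac43$. By Lemma \ref{lem_tilt}, the right side is at least
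\[
c\left(|X|^2+|Y|^2+|k|^2+|\zeta|^2+\Lambda^2\right)-C(1+b)\nu^2.
\]
Moreover, $b|\nabla t|\le|X|+C(|k|+|\zeta|+\Lambda)$. Since $\nu^2\le1+C|\nabla t|^2$, the error term is absorbed up to a constant once $b$ is large. We fix such a $b$.

Suppose that $\phi=\delta|\chi_\pm|$. Then $\Lambda\le\delta A$ and $X=qG+O(\Lambda)$, with $G$ as in Lemma \ref{lem_curv}. By that lemma, the right side is at least $c(A^2+|X|^2+|Y|^2)-C\Lambda^2$. For $\delta$ small, this proves \eqref{eq_div}.

Let $\eta$ be a cutoff function of $z$ which equals $1$ for $|z-z_0|\le1$ and has support in $|z-z_0|<2$. Then $|\nabla\eta|\le C$, and $\eta$ vanishes near $\partial\Gamma$. Testing \eqref{eq_div} with $\eta^{q+2}$ and using that $t$ is bounded, we obtain
\[
\int\phi^{q+2}\eta^{q+2}\le C\int\phi^q\eta^q\left(\eta^2+|\nabla\eta|^2\right).
\]
The claim follows from H\"older's inequality and Lemma \ref{lem_flux}.
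\end{proof}

\begin{bem}\label{bem_flat}
For extremal graphs in a flat ambient space, Lemma \ref{lem_curv} holds without error term wherever $A>0$. Take $b=0$ and $\phi=\max(\delta,A)$ in the proof above. Where $\phi=\delta$, we have $\dive(wV)\ge\frac32w|Y|^2$ by \eqref{eq_f}. Letting $\delta\to0$ gives
\[
\int A^{q+2}\eta^{q+2}\le C\int|\nabla\eta|^{q+2}
\]
for all compactly supported $\eta\ge0$. Since $q+2>3$, an entire extremal graph with $\Lambda$ and $1/f$ bounded is flat.
\end{bem}

\begin{kor}\label{kor_sup}
On $\Gamma\in\G_R$, the function $Q=\Lambda+A+|Y|+|\zeta|$ is bounded on $\{2\le z\le R-2\}$ by a constant independent of $R$ and $\Gamma$.
\end{kor}
\begin{proof}
Otherwise there are graphs $\Gamma_j$ and heights $z_j$ for which the maximum of $(1-|z-z_j|)Q$ tends to infinity. Let it be attained at $p_j$, and let $\lambda_j=Q(p_j)$. Since $|\nabla z|\le1$, we have $Q\le2\lambda_j$ on intrinsic balls about $p_j$ that lie in $\{|z-z_j|\le1\}$ and whose radii $r_j$ satisfy $r_j\lambda_j\to\infty$. We rescale by $\lambda_j$. By Lemma \ref{lem_local}, a subsequence converges smoothly to a complete manifold, together with $\chi_\pm$, $\zeta$, $Y$ and $\Lambda/\lambda_j$.

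If the limit of $(\Lambda+A)/\lambda_j$ is positive somewhere, then the integral in Proposition \ref{prop_Lp} is at least $c\lambda_j^{q-1}\to\infty$, which is impossible. So this limit vanishes, and with it the rescaled ambient curvature. By the Gauss and Ricci equations, the limit manifold is flat and $d\zeta=0$. By \eqref{eq_f} and \eqref{eq_zeta}, the closed forms $Y\mp\zeta$ satisfy $\dive(Y\mp\zeta)+|Y\mp\zeta|^2=0$. On the universal cover $\R^3$, they are therefore logarithmic derivatives of positive harmonic functions, and they vanish. This contradicts the fact that the limit of $Q/\lambda_j$ equals $1$ at the base point.
\end{proof}

\section{Existence of extremal graphs}\label{sec_graphs}

We regard $\tau$ and $u$ as functions on $\Omega$. In local coordinates $y^a$, let $\gamma$ be the induced metric of $\Gamma$. Then $\Gamma$ is extremal if and only if
\begin{equation}\label{eq_system}
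\mathcal L\tau=\tr_\Gamma\Hess t,\qquad\mathcal Lu=0,\qquad\mathcal L=\gamma^{ab}\partial_a\partial_b+(\tr_\Gamma\Hess y^c)\,\partial_c.
\end{equation}
Here $\Hess$ is the ambient Hessian. The scalar operator $\mathcal L$ is elliptic and globally defined. Its coefficients and the right-hand side depend only on $(y,\tau,d\tau,du)$.

\begin{prop}\label{prop_compact}
For each $R_0$, the slices of the graphs in $\bigcup_{R\le R_0}\G_R$ are uniformly spacelike, and $(\tau,u)$ is uniformly bounded in $C^3(\Omega)$.
\end{prop}
\begin{proof}
By Proposition \ref{prop_gradient}, $\Lambda$ and $1/f$ are bounded. So $(\tau,u)$ is bounded in $C^1$, and \eqref{eq_system} is uniformly elliptic. By Schauder theory, it suffices to bound $A$.

Suppose that $\max A\to\infty$ along a sequence, and rescale by $\max A$ about a maximum point. The rescaled functions have bounded first and second derivatives. By Schauder theory, they subconverge smoothly to an extremal graph in a flat ambient space, with $\Lambda$ and $1/f$ bounded and $A=1$ at some point. The limit is defined either on $\R^3$, or on a half-space $\{y^3\ge0\}$ with $\tau=u=0$ on the boundary. In the second case, we reflect it by the isometry $(t,y^1,y^2,y^3,z)\mapsto(-t,y^1,y^2,-y^3,-z)$. This gives an entire solution of class $C^{1,1}$, which is then smooth. In both cases we contradict Remark \ref{bem_flat}.
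\end{proof}

\begin{thm}\label{thm_graphs}
The class $\G_R$ is non-empty for every $R\ge0$.
\end{thm}
\begin{proof}
Let $\mathcal O\subset C^{1,\alpha}(\Omega,\R^2)$ be the set of pairs $(\tau,u)$ for which $\tau$ defines a slice. It is open in the subspace where $\tau$ vanishes on $\partial\Omega$. For such a pair, we freeze the coefficients and the right-hand side of \eqref{eq_system} and solve the two linear Dirichlet problems with the boundary values of $\G_R$. This defines a map $\mathcal T_R$, which is compact on bounded, uniformly spacelike sets and has fixed point set $\G_R$. By Proposition \ref{prop_compact}, the fixed points for $R\le R_0$ form a compact subset of $\mathcal O$. So the Leray--Schauder degree of $\mathrm{id}-\mathcal T_R$ is independent of $R$.

The map $\mathcal T_0$ takes values in $\{u=0\}$. Its degree is therefore that of the scalar problem $\tr k=0$ for slices. Let $H_t$ be the function on $\M$ given by the mean curvature of the level sets of $t$. We deform the scalar problem to
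\[
\tr k=s(H_t+t),\qquad0\le s\le1.
\]
We use Bartnik's gradient estimate \cite[Theorem 3.1]{Bartnik}. It states that a slice in $W$ whose mean curvature is the restriction of a function on $\M$ has $\Lambda\le C$, where $C$ depends only on the wedge and on the $C^1$-norm of that function. Scalar quasilinear theory \cite[Chapter 13]{GT} then gives $C^{1,\alpha'}$-bounds for some $\alpha'>0$, and Schauder theory gives higher bounds. So the degree is independent of $s$.

For $s=1$, the maximum principle shows that $\tau=0$ is the only solution. The linearization at $\tau=0$ is an elliptic operator with zeroth-order coefficient $-1$, so it is invertible. Hence the degree is $\pm1$.
\end{proof}

\section{Extremal surfaces}\label{sec_surfaces}

\subsection{The strict null energy condition}

\begin{prop}\label{prop_strict}
Assume that the null energy condition is strict. Then there are closed embedded surfaces in slices, each bounding a domain together with $\partial_0\Omega$, that converge smoothly to a closed immersed extremal surface $\Sigma$ in $W$. We have $|\Sigma|\le\am$, and there are functions $v_\pm>0$ on $\Sigma$ with $(\J v)_\pm\ge0$.
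\end{prop}
\begin{proof}
Choose $\Gamma_R\in\G_R$ and let $R\to\infty$. Since $\int f\le C$, there are heights $z_R$ such that the slabs $\{|z-z_R|\le\sqrt R\}$ lie in $\{2\le z\le R-2\}$ and the integral of $f$ over them tends to zero. By Corollary \ref{kor_sup} and Lemma \ref{lem_local}, the graphs have bounded geometry and bounded $|\nabla\log f|$ in these slabs. Hence $f\to0$ uniformly on $\{|z-z_R|\le\sqrt R-1\}$.

Thus $|\nabla z|\to1$ there, and the level sets $\{u=z_R\}$ are smooth surfaces of bounded geometry. By Lemma \ref{lem_flux}, their areas are at most $\am+o(1)$. A subsequence converges smoothly to a closed immersed spacelike surface $\Sigma$ with $|\Sigma|\le\am$. The translated graphs converge to $\Sigma\times\R$, so $\Sigma$ is extremal.

On each component, we divide $f$ by its value at a base point and pass to the limit. In a null frame independent of $z$, we obtain a positive solution $\tilde v$ of $\partial_z^2\tilde v=\J\tilde v$ on $\Sigma\times\R$, where $\J$ is the Jacobi operator of $\Sigma$. The off-diagonal coefficients in \eqref{eq_jacobi} are strictly negative. By the Krein--Rutman theorem, $\J$ and its adjoint have positive eigenfunctions $v$ and $v^*$ with the same real eigenvalue $\lambda$. The function $y(z)=\int_\Sigma\ip{v^*,\tilde v}$ is a positive solution of $y''=\lambda y$ on all of $\R$. Hence $\lambda\ge0$.
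\end{proof}

\subsection{Compactness of stable extremal surfaces}

The bound on $\Lambda$ depends on the strictness of the energy condition. To remove this assumption, we estimate the quantity
\[
P=\big((|\chi_+|+a_+)(|\chi_-|+a_-)\big)^{1/2},
\]
which is independent of the null frame. In the frame with $a_+=a_-=\nu$, we see that a bound on $P$ controls both the tilt and the second fundamental form of a surface.

\begin{prop}\label{prop_stable}
Let $g_j\to g$ smoothly, where each $g_j$ satisfies the null energy condition on $W$. Let $\Sigma_j$ be closed immersed $g_j$-extremal surfaces in $W$ carrying functions $v_\pm>0$ with $(\J v)_\pm\ge0$. Then $P$ is bounded on $\Sigma_j$ independently of $j$.
\end{prop}
\begin{proof}
Choose the frame in which $v_+=v_-=:f$, and let $U=\frac12|\chi_+||\chi_-|$. The Gauss curvature is $K=\frac12(|k|^2-|h|^2)+\ip{R(e_1,e_2)e_2,e_1}$. Adding the two inequalities $(\J v)_\pm\ge0$ gives
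\[
\frac{\Delta f}{f}\le K-\tfrac12\left(|k|^2+|h|^2\right)-\mathrm{Ein}(n,n),
\]
where $\mathrm{Ein}$ is the Einstein tensor. By \eqref{eq_nec}, $\mathrm{Ein}(n,n)\ge-C$. Thus
\begin{equation}\label{eq_stab}
\Delta f\le(K-U+C)f,\qquad|K|\le U+C\nu^2.
\end{equation}
Let $\Theta$ be the product of the $(2,0)$-parts of $\chi_+$ and $\chi_-$. This quartic differential is independent of the frame, and $|\Theta|$ is a constant multiple of $U$. From \eqref{eq_codazzi}, \eqref{eq_sizes} and $\Delta t=\tr_\Sigma\Hess t$, we obtain
\begin{equation}\label{eq_theta}
|\bar\partial\Theta|\le C\nu P^2,\qquad|\Delta t|\le C\nu^2,\qquad|\nabla\Delta t|\le C\nu P^2.
\end{equation}

Suppose that $\lambda_j=\max P\to\infty$, and rescale by $\lambda_j$ about a maximum point $p_j$. The rescaled surfaces have bounded curvature. If they collapse, we pass to the universal covers of larger and larger balls about $p_j$. In dimension two these covers do not collapse, since the balls then lie in thin cylinders, tori or their quotients \cite{CG}. All the inequalities above lift. A subsequence converges in $C^{1,\alpha}$ to a complete surface of bounded curvature. By \eqref{eq_theta}, $\Theta$ converges locally uniformly and $t$ converges in $C^2_{\mathrm{loc}}$. By \eqref{eq_stab}, the limit and its universal cover satisfy
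\begin{equation}\label{eq_stab2}
\int(U-K)\eta^2\le\int|\nabla\eta|^2
\end{equation}
for compactly supported $\eta$.

The limit is parabolic, by the argument of Fischer-Colbrie--Schoen \cite{FCS}. Indeed, suppose that its universal cover is the unit disc with metric $m^{-2}|dx|^2$. Inserting $m\eta$ in \eqref{eq_stab2} gives $\int\eta^2|dm|^2\,dx\le\int m^2|d\eta|^2\,dx$, with Euclidean norms. For cutoff functions of the complete metric, the right side tends to zero. So $m$ is constant, which contradicts completeness.

In the limit, $t$ is bounded and $|\Delta t|\le C|\nabla t|^2$. So $e^{Ct}$ is bounded and subharmonic, and $t$ is constant. Hence $\nu/\lambda_j\to0$ locally uniformly. In the limit, $\Theta$ is therefore holomorphic and $|K|\le U$. Parabolicity and \eqref{eq_stab2} now give $K=U$. If $U\not\equiv0$, then $\Delta\log U\ge4K=4U$. As $U$ is bounded, it is constant, and this inequality forces $U=0$. So $U\equiv0$ in any case.

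Finally, the intrinsic Hessian of $t$ on $\Sigma_j$ is a multiple of $a_+\chi_-+a_-\chi_+$, with a factor bounded above and below, up to an error $O(\nu^2)$. So this tensor is $o(\lambda_j^2)$ at $p_j$. Since
\[
\left(a_+|\chi_-|+a_-|\chi_+|\right)^2\le|a_+\chi_-+a_-\chi_+|^2+8\nu^2U,
\]
all terms in $P^2=2U+a_+|\chi_-|+a_-|\chi_+|+\nu^2$ are $o(\lambda_j^2)$ at $p_j$. This is a contradiction.
\end{proof}

\subsection{Proof of the main result}

\begin{thm}\label{thm_main}
Let $W$ be a barrier wedge in a globally hyperbolic four-dimensional spacetime satisfying the null energy condition. Then the interior of $W$ contains a smooth, stable, enclosing extremal surface $\Sigma$ with $|\Sigma|=\am$. Every enclosing extremal surface has area at least $|\Sigma|$.
\end{thm}
\begin{proof}
Let $g_j=\exp(-2e^{bt}/j)\,g$, where $b$ is so large that $\Hess e^{bt}$ is positive on null vectors over $W$. Then $g_j$ satisfies the strict null energy condition on $W$. The slices are unchanged, \eqref{eq_barrier} holds for large $j$, and the maximin values converge to $\am$. We apply Proposition \ref{prop_strict} to each $g_j$.

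By Proposition \ref{prop_stable} and the area bound, the resulting surfaces subconverge smoothly to a closed immersed $g$-extremal surface $\widetilde\Sigma$ with $|\widetilde\Sigma|\le\am$. The normalized principal eigenfunctions also subconverge, so $\widetilde\Sigma$ is stable. By a diagonal argument, $\widetilde\Sigma$ is a smooth limit of embedded surfaces $\Sigma_j$ in slices, each bounding a domain together with $\partial_0\Omega$. In particular, $\widetilde\Sigma$ is achronal. The next two steps are forms of the maximum principle for null hypersurfaces, cf.\ \cite{Galloway}.

We first show that $\widetilde\Sigma$ misses $\partial W$. Suppose that it contains a point $p\in\partial W$, say with $t(p)\ge0$. Then $p$ lies on an inward future null normal geodesic of $\partial\Omega$, with no focal point before $p$. Its initial expansion is negative by \eqref{eq_barrier}. We bend $\partial\Omega$ slightly into $S\setminus\Omega$, keeping it tangent at the foot point. This gives a null hypersurface which is smooth at $p$ and has negative expansion there, by the Raychaudhuri equation. Near $p$, the surface $\widetilde\Sigma$ lies on its past side. The expansion of $\widetilde\Sigma$ at $p$ along the generator is then negative as well, a contradiction.

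Next, we show that the image of $\widetilde\Sigma$ is embedded. Let $\Sigma'$ and $\Sigma''$ be two local sheets through a point $p$. They are limits of disjoint discs whose union is acausal. So near $p$, the sheet $\Sigma''$ lies in the closure of one of the two regions spacelike to $\Sigma'$. This closure is $\{x_+\ge0,\ x_-\ge0\}$, where $x_\pm$ are optical functions vanishing on the two null hypersurfaces through $\Sigma'$. The two null hypersurfaces that bound it have non-positive expansion in the direction away from $\Sigma'$. Since $\Sigma''$ is extremal, it follows that
\[
\Delta x_\pm\le C(x_\pm+|\nabla x_\pm|)\qquad\text{on }\Sigma''.
\]
As $x_\pm(p)=0$, the strong maximum principle gives $x_\pm\equiv0$. So the two sheets coincide.

Thus $\widetilde\Sigma$ covers an embedded achronal surface in the interior of $W$. Let $\Sigma$ be the union of the components that are covered an odd number of times. The projections of the domains bounded by $\partial_0\Omega$ and $\Sigma_j$ converge to a domain bounded by $\partial_0\Omega$ and the projection of $\Sigma$. So $\Sigma$ is enclosing, and Lemma \ref{lem_focusing} gives
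\[
\am\le|\Sigma|\le|\widetilde\Sigma|\le\am.
\]
Hence $\Sigma=\widetilde\Sigma$ and $|\Sigma|=\am$. The last claim is Lemma \ref{lem_focusing}.
\end{proof}

\section{Outlook}\label{sec_outlook}

We have treated closed surfaces in a compact wedge. Surfaces anchored at the conformal boundary of an asymptotically anti-de\,Sitter spacetime would require additional estimates at infinity. Wedges that reach a singularity would require barriers in the time direction, as discussed in \cite{Wall,MWW}. We do not address either case here.

The dimension enters in two places. Corollary \ref{kor_sup} needs the exponent $q+2$ to exceed the dimension of the graph, and Proposition \ref{prop_stable} uses the conformal structure of a surface. Some restriction is necessary, since area minimizing hypersurfaces can be singular in high dimensions. It would be interesting to know whether Theorem \ref{thm_main} holds in spacetime dimensions five to eight.

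\appendix

\section{The null Simons identity}

The following is an analogue of the null Simons identity of \cite{KW} on an extremal submanifold, together with the refined Kato inequality of \cite{SSY}.

\begin{lem}\label{lem_simons}
Let $\Gamma$ be a three-dimensional extremal submanifold of $W\times\R$, let $\chi=\chi_\pm$, and let $\kappa<\frac23$. Where $\chi\ne0$,
\[
|\chi|\,D^2|\chi|\ge\left(|k|^2-|h|^2\right)|\chi|^2+\kappa\big|D|\chi|\big|^2-C_\kappa\left(\Lambda^2A^2+\Lambda^4\right).
\]
\end{lem}
\begin{proof}
Take $\chi=\chi_+$. The derivative $D$ of the right side of \eqref{eq_codazzi} is $O(\Lambda^3+\Lambda^2A)$. Using \eqref{eq_codazzi} twice and $\tr\chi=0$, we find
\[
D^2\chi_{jk}=[D_i,D_j]\chi_{ik}+O(\Lambda^3+\Lambda^2A).
\]
We contract this with $\chi_{jk}$. The curvature $d\zeta$ of the normal bundle does not contribute, because it is antisymmetric and is paired with the symmetric tensor $\chi_{ik}\chi_{jk}$.

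Let $(e_i)$ diagonalize $\chi_+$ with eigenvalues $\lambda_i$, and let $\mu_i=\chi_-(e_i,e_i)$. By the Gauss equation, the sectional curvatures are $K_{ij}=-\frac12(\lambda_i\mu_j+\lambda_j\mu_i)+O(\Lambda^2)$. The intrinsic curvature contributes $\sum_{i<j}K_{ij}(\lambda_i-\lambda_j)^2$. Since $\sum\lambda_i=\sum\mu_i=0$,
\[
-\tfrac12\sum_{i,j}\lambda_i\mu_j(\lambda_i-\lambda_j)^2=\sum_i\lambda_i^2\sum_j\lambda_j\mu_j=|\chi_+|^2\ip{\chi_+,\chi_-}.
\]
As $\ip{\chi_+,\chi_-}=|k|^2-|h|^2$, we obtain
\[
\ip{\chi,D^2\chi}=\left(|k|^2-|h|^2\right)|\chi|^2+O(\Lambda^2A^2+\Lambda^3A).
\]

By \eqref{eq_codazzi}, $D\chi$ differs by $O(\Lambda^2)$ from a totally symmetric, trace-free tensor $B$. In dimension three, such a tensor satisfies $|\chi|^2|B|^2\ge\frac53\sum_i\ip{\chi,B(e_i,\cdot,\cdot)}^2$, see \cite{SSY}. Hence $|D\chi|^2\ge(1+\kappa)|D|\chi||^2-C_\kappa\Lambda^4$. The claim follows from
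\[
|\chi|\,D^2|\chi|=\ip{\chi,D^2\chi}+|D\chi|^2-\big|D|\chi|\big|^2.\qedhere
\]
\end{proof}

\section{Local regularity}

\begin{lem}\label{lem_local}
There are $r_0>0$ and constants $C_m$ with the following property. Let $\Gamma\in\G_R$, and suppose that $Q\le\lambda$ on an intrinsic ball of radius $1/\lambda$ about $p$ that misses $\partial\Gamma$. After rescaling by $\lambda$, the injectivity radius at $p$ is at least $r_0$. On the ball of radius $r_0$, the $m$-th derivatives of the curvature of $\Gamma$ and of $\chi_\pm$, $\zeta$, $Y$ and $\Lambda/\lambda$ are bounded by $C_m$.
\end{lem}
\begin{proof}
Use ambient normal coordinates at $p$ with respect to the frame $\lambda^{-1}(n,e,e_i)$. These vectors have $|\cdot|_E\le C\Lambda/\lambda\le C$. So the coordinates are defined on a ball of uniform size, and the radially parallel frame has tilt at most $C\lambda$ there. The components of $\nabla^mR$ in that frame are $O(\lambda^{2+m})$. Hence the rescaled ambient metric is bounded in every $C^m$ in these coordinates.

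The rescaled derivative of the frame $(n,e,e_i)$ along $\Gamma$ is controlled by $\chi_\pm$ and $\zeta$, and is therefore bounded. So $\Gamma$ is a graph over its tangent space on a ball of uniform size, with bounded second derivatives. The graph satisfies an elliptic system of the form \eqref{eq_system}, and Schauder theory bounds all its derivatives.

Now choose a null frame determined by these coordinates. The null components of $Z^\perp/f(p)$ in this frame are bounded above and below, because $Y$ and $\zeta$ are bounded. They solve the linear system $\J v=0$, so all their derivatives are bounded. They determine $f/f(p)$ and the boost to the frame $(n,e)$. The remaining bounds follow.
\end{proof}

\end{document}
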